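\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fnorm}[1]{\lVert#1\rVert_{\mathrm F}}
\newcommand{\pnorm}[1]{\lVert#1\rVert_{\mathrm{pair}}}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\title{Robust Mean Estimation Without Certificates\\ in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

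\begin{document}
\maketitle

\begin{abstract}
We study robust mean estimation in $\R^d$ when all that is known about the distribution is a bound on its $q$-th moment in every direction. With an $\e$-fraction of outliers, the optimal error is of order $\e^{1-1/q}$. Known polynomial-time algorithms stop at $\sqrt\e$ unless the moment bound has a sum-of-squares certificate or the distribution has additional structure. Without such assumptions, all previous algorithms with dimension-free error $o(\sqrt\e)$ that we are aware of take time $2^{\Omega(d)}$.

For every even $q\ge4$, we attain the optimal error in time $2^{\tilde O(\sqrt d)}$, from polynomially many samples and with no further assumption. In the same time, we robustly estimate the mean and covariance of every hypercontractive distribution in affine-invariant norms.

These results follow from an approximation scheme for the $2\to q$ norm of an arbitrary $n\times d$ matrix, with running time $n^{O(1)}\cdot 2^{\tilde O(\min\{\sqrt d,\,n^{1/q}\})}$. The exponent is the square root of the one given by exhaustive search and by the algorithm of Barak, Brand\~ao, Harrow, Kelner, Steurer and Zhou. We condition a pseudo-distribution on noisy observations of its variable and then round it to a Gaussian. The error of this rounding is controlled by a new decomposition theorem for tensors.
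\end{abstract}

\tableofcontents

\section{Introduction}

In robust mean estimation we receive samples from an unknown distribution over $\R^d$, an $\e$-fraction of which has been replaced by an adversary, and we wish to recover the mean of the distribution. Since the works \cite{DKK+16,LRV16}, this task can be solved in polynomial time with error independent of the dimension. For Gaussian data, the error of efficient algorithms is within a logarithmic factor of the optimum. For data with bounded covariance it is $O(\sqrt\e)$, which is optimal \cite{DKK+17,SCV18}.

The range between these two cases is much less understood. If the $q$-th moment of every one-dimensional projection is bounded, the optimal error is $\Theta(\e^{1-1/q})$. Efficient algorithms reach this rate if the moment bound has a low-degree sum-of-squares proof \cite{HL18,KSS18}, or if the covariance is known \cite{DKP20}. Novikov, Steurer and Tiegel \cite{NST23} go below $\sqrt\e$ for symmetric product and elliptical distributions, by transforming the noise into a well-behaved one. They also emphasize that moment bounds by themselves seem to be of no help to efficient algorithms, in view of the hardness results of Hopkins and Li \cite{HL19}. In fact, to our knowledge, the only way to turn a bare moment bound into dimension-free error $o(\sqrt\e)$ has been to spend time exponential in $d$. This leads to the following question.

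\begin{quote}\centering\itshape
Does optimal robust estimation under bounded moments require exponential time?
\end{quote}

We show that it does not: time $2^{\tilde O(\sqrt d)}$ suffices for every even $q$.

\paragraph{Directional Moments and $2\to q$ Norms.}
The computational obstacle is to find a direction in which the data has a large $q$-th moment. If the centered samples are the rows of $A\in\R^{n\times d}$, this means approximating
\[
\norm{A}_{2\to q}=\max_{\norm{v}=1}\norm{Av}_q\,.
\]
This problem is well studied in its own right, because of its connections to small-set expansion, quantum separability and sparse vectors in subspaces \cite{BBH+12}. Our main technical result is a faster worst-case algorithm for it.

\subsection{Problem Set-Ups and Results}

Throughout, $q\ge4$ is a fixed even integer. The notation $\tilde O$ hides a factor $(2+\log_2 d)^{C}$, where $C$ depends only on $q$.

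\begin{definition}
Points $y_1,\dots,y_n$ form an \emph{$\e$-corrupted sample} from $\mathcal D$ if they arise from $n$ independent samples of $\mathcal D$ by replacing at most $\e n$ of them. The replacement may depend on the samples in an arbitrary way.
\end{definition}

\begin{definition}
Let $\mathcal D$ have mean $\mu^*$ and covariance $\Sigma^*$. It has \emph{$\sigma$-bounded $q$-th moments} if $\E_{x\sim\mathcal D}\ip{x-\mu^*,v}^q\le\sigma^q\norm v^q$ for all $v$. It is \emph{$(q,\sigma)$-hypercontractive} if $\E_{x\sim\mathcal D}\ip{x-\mu^*,v}^q\le\sigma^q(v^\top\Sigma^*v)^{q/2}$ for all $v$.
\end{definition}

Neither definition asks for a proof of the inequality in any proof system.

\paragraph{Results.}
Our result for mean estimation is the following.

\begin{theorem}\label{thm:mean}
There is an absolute constant $C$ such that the following holds. Let $\mathcal D$ have $\sigma$-bounded $q$-th moments, let $\e\le1/C$, and let $n\ge Cd^q\log(2/\beta)/\e^2$. Given $\sigma$ and an $\e$-corrupted sample of size $n$, one can compute in time $n^{O(1)}\cdot2^{\tilde O(\sqrt d)}$ a vector $\hat\mu$ that with probability at least $1-\beta$ satisfies
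\[
\norm{\hat\mu-\mu^*}\le O(\sigma\e^{1-1/q})\,.
\]
\end{theorem}

The error is optimal up to an absolute constant. To see this, compare a point mass with the distribution that moves an $\e$-fraction of it by $\Theta(\sigma\e^{-1/q})$. We have not tried to optimize the number of samples. There is also an affine-invariant version, which recovers the covariance as well.

\begin{theorem}\label{thm:cov}
There is an absolute constant $C$ such that the following holds. Let $\mathcal D$ be $(q,\sigma)$-hypercontractive with $\Sigma^*\succ0$, let $\sigma^2\e^{1-2/q}\le1/C$, and let $n\ge Cd^q\log(2/\beta)/\e^2$. Given $\sigma$ and an $\e$-corrupted sample of size $n$, one can compute in time $n^{O(1)}\cdot2^{\tilde O(\sqrt d)}$ estimates $\hat\mu,\hat\Sigma$ that with probability at least $1-\beta$ satisfy
\[
\norm{(\Sigma^*)^{-1/2}(\hat\mu-\mu^*)}\le O(\sigma\e^{1-1/q})\,,\qquad
\norm{(\Sigma^*)^{-1/2}\hat\Sigma(\Sigma^*)^{-1/2}-\Id}\le O(\sigma^2\e^{1-2/q})\,.
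\]
\end{theorem}

Both theorems are consequences of the following approximation scheme.

\begin{theorem}\label{thm:norm}
There is a randomized algorithm that, given $A\in\R^{n\times d}$ and $\delta\in(0,1)$, finds with probability at least $1/2$ a unit vector $w$ with $\norm{Aw}_q\ge(1-\delta)\norm A_{2\to q}$. Its running time is
\[
n^{O(1)}\cdot\exp\Big(\tilde O\big(\min\{\sqrt d,\,n^{1/q}\}\big)\cdot\delta^{-C}\Big)\,,
\]
where $C$ depends only on $q$.
\end{theorem}

\paragraph{Previous Algorithms and Possible Extensions.}
Searching a net of the sphere approximates $\norm A_{2\to q}$ in time $2^{O(d)}$. Barak et al.\ \cite{BBH+12} decide whether a subspace of $\R^n$ is hypercontractive, with a constant gap, in time $2^{O(n^{2/q})}$. Recently, Jeronimo, Wu and Xu \cite{JWX26} obtained a multiplicative $(1+\delta)$-approximation for $q=4$ from sum-of-squares in comparable time. Theorem~\ref{thm:norm} lowers the exponents $d$ and $n^{2/q}$ to their square roots. For the $2\to4$ norm of a subspace of $\R^n$, the exponent drops from $\sqrt n$ to $n^{1/4}$.

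The exponent $n^{2/q}$ gives no saving in robust estimation, since an isotropic point set with bounded $q$-th moments has $n=\Omega(d^{q/2})$ points. In polynomial time, Hopkins and Tiegel \cite{HT26} obtain error $O(\e^{3/4}d^{1/8})$ for $q=4$. This improves on $\sqrt\e$ when $\e\ll d^{-1/2}$.

We do not settle whether dimension-free error $o(\sqrt\e)$ is possible in polynomial time, and we do not know whether the exponent $\sqrt d$ is optimal. Under the Exponential Time Hypothesis, approximating the $2\to4$ norm within a constant factor requires quasi-polynomial time \cite{BBH+12}. So Theorem~\ref{thm:norm} itself is unlikely to have a polynomial-time version.

\subsection{Related Work}

We refer to \cite{DK23} for an account of algorithmic robust statistics, including the filtering method used in Section~\ref{sec:filter}. Sum-of-squares certificates for moments are now known to exist for all sub-Gaussian distributions \cite{DHPT25} and all log-concave distributions \cite{Sto26}. These results do not apply when only finitely many moments are bounded.

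\paragraph{Other Results on Rounding and Decomposition.}
The closest work in spirit is that of Barak, Kothari and Steurer \cite{BKS17}. They reweigh pseudo-distributions by polynomials of degree $\tilde O(\sqrt d)$ to solve the Best Separable State problem with perfect completeness. Our conditioning is a polynomial version of Eldan's stochastic localization \cite{Eld13,EM22}. We choose its length by the entropy argument of \cite{BRS11,BH13}. We also use the generator form of Stein's method \cite{Bar90} and the round-or-cut paradigm \cite{CFLP00}.

Our tensor decomposition is motivated by the existence of pendant pairs for symmetric submodular functions \cite{Que98}. One step of its proof is a form of weak monotonicity of quantum entropy, related to the operator inequality of \cite{LKH23}.

\section{Techniques}

Once we can find a direction with nearly maximal $q$-th moment, the usual filter gives Theorems~\ref{thm:mean} and~\ref{thm:cov}. So we focus on maximizing $f(v)=\norm{Av}_q^q$ over the unit sphere. In this informal overview, $\norm A_{2\to q}=1$ and we ignore logarithmic factors.

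\paragraph{Noisy observations and Gaussian rounding.}
Think of a pseudo-distribution as a distribution over maximizers $v$. Sampling from the Gaussian with the same mean and covariance need not preserve the value of $f$. We therefore first condition on an observation $u=\sqrt t\,v+g$, where $g\sim N(0,\Id)$. This costs degree $O(t)$. For $t\gg d$ the observation reveals $v$. We will use only $t\approx\sqrt d$.

Let $m(u)$ and $\Sigma(u)$ be the posterior mean and covariance. They satisfy $\nabla m=\sqrt t\,\Sigma$. Stein's method expresses the error of Gaussian rounding through terms $\ip{T,\kappa_j}$ with $3\le j\le q$. Here $T$ is an average of $j$-th derivatives of $f$, and, in terms of the Hermite tensors $H_b$,
\[
\kappa_j=t^{-(j-1)/2}\,\E_g[m\otimes H_{j-1}(g)]=t^{-(j-2)/2}\,\E_g[\Sigma\otimes H_{j-2}(g)]\,.
\]
Since $\Tr\Sigma\le1$, such a term is at most $t^{-(j-2)/2}$ times the expected operator norm of a random matrix. This matrix is obtained by contracting all but two legs of $T$ with Gaussians. If its norm is $d^{(j-2)/4}$, then $t\approx\sqrt d$ suffices.

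\paragraph{Choosing the two remaining legs.}
The norm can be much larger than that. Take $T_{i_1i_2i_3i_4}=\Id_{i_1i_2}\Id_{i_3i_4}$, which occurs in the fourth moment of a Gaussian. Keeping legs $1$ and $3$ gives the matrix $gg^\top-\Id$, of norm about $d$. Keeping legs $1$ and $2$ gives $(\norm g^2-d)\Id$, of norm about $\sqrt d$.

The two formulas for $\kappa_j$ together show that it is a symmetric tensor. So we may split $T$ into pieces and keep a different pair of legs in each piece. Our main lemma (Theorem~\ref{thm:split}) says that a good splitting always exists. Its only hypothesis is a bound on the Frobenius norm of $T$ after two legs are restricted to a subspace. For moment tensors, this bound follows from H\"older's inequality.

\paragraph{From distributions to pseudo-distributions.}
The splitting depends on $v$ in a non-polynomial way, so the above is not a sum-of-squares proof. It does show that a certain polynomial, which we can compute from the pseudo-distribution, is non-negative on the sphere. If the pseudo-expectation of this polynomial is not too negative, the rounding succeeds. Otherwise, we add its non-negativity as a constraint and solve the relaxation again. This can happen at most $2^{\tilde O(t)}$ times.

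\section{Preliminaries}

\paragraph{Notation.}
We write $L=2+\log_2d$. From Section~\ref{sec:round} on, and in the present section, $C$ denotes a constant that depends only on $q$ and may change from line to line. The norm $\norm\cdot$ is the Euclidean or operator norm, $\fnorm\cdot$ is the Frobenius norm, and $\norm\cdot_1$ is the nuclear norm. As is customary, we assume exact real arithmetic and exact solutions of semidefinite programs.

\paragraph{Tensors.}
All tensors are over $\R^d$ and have order at most $q$. We call their index positions \emph{legs}. For a set $I$ of legs, $\norm T_I$ is the operator norm of the flattening of $T$ with rows indexed by $I$ and columns indexed by the other legs. We write $T[h]$ for the contraction of specified legs of $T$ with $h$, and $\Pi^{(a)}T$ for the result of applying the matrix $\Pi$ to leg $a$. We use two further norms:
\[
\pnorm T=\max_{a\ne b}\ \max_{\Pi}\frac{\fnorm{\Pi^{(a)}\Pi^{(b)}T}}{\sqrt{\rank\Pi}}\,,\qquad
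\norm T_{a|b}=\max_{I:\ a\in I,\ b\notin I}\norm T_I\,,
\]
where $\Pi$ ranges over nonzero orthogonal projectors. Note that $\fnorm T\le\sqrt d\,\pnorm T$. For a matrix, projecting onto the span of the top left and right singular vectors shows that $\norm T\le\sqrt2\,\pnorm T$.

The Hermite tensors are $H_b(g)=\E_{g'}(g+\mathrm ig')^{\otimes b}$ with $g'\sim N(0,\Id)$. They are symmetric. Let $g\sim N(0,\Id)$ and $b\ge1$, and let $\phi$ be smooth, with $\phi$ and $\nabla\phi$ of polynomial growth. Then
\begin{equation}\label{eq:ibp}
\E H_b(g)=0\,,\qquad \E[\phi(g)H_b(g)]=\E[\nabla\phi(g)\otimes H_{b-1}(g)]\,.
\end{equation}
If $g=(g_1+\dots+g_b)/\sqrt b$ for independent standard Gaussian vectors $g_i$, then
\begin{equation}\label{eq:decouple}
H_b(g)=b^{b/2}\,\E[g_1\otimes\dots\otimes g_b\mid g]\,.
\end{equation}

\paragraph{Pseudo-Expectations.}
A \emph{pseudo-expectation of degree $k$} is a linear functional $\pE$ on polynomials of degree at most $k$ in $v\in\R^d$ that satisfies $\pE1=1$, $\pE p^2\ge0$ and $\pE[(\norm v^2-1)p]=0$ whenever the degrees permit. Evaluation at a unit vector is an example. The moment vectors $(\pE v^\alpha)_{|\alpha|\le k}$ form the feasible set of a semidefinite program of size $(d+1)^{O(k)}$.

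Pseudo-expectations satisfy the Cauchy--Schwarz inequality. They also satisfy $|\pE v^\alpha|\le1$, and $\pE[p^2\ip{v,e}^2]\le\pE p^2$ for unit vectors $e$. Two polynomials that agree on the sphere differ by a multiple of $\norm v^2-1$, so they have the same pseudo-expectation.

The mean $m=\pE v$ and covariance $\Sigma=\pE vv^\top-mm^\top$ satisfy $\Sigma\succeq0$ and $\norm m^2+\Tr\Sigma=1$. We define
\[
\gamma(\pE)=N(m,\Sigma)\,,\qquad \rho(\pE)=\tfrac12\,\pE\,(1,v)(1,v)^\top\,.
\]
The matrix $\rho(\pE)$ is a density matrix, that is, positive semidefinite with trace one.

\section{Filtering Algorithm for Bounded Moments}\label{sec:filter}

In this section we derive Theorems~\ref{thm:mean} and~\ref{thm:cov} from Theorem~\ref{thm:norm}. The argument is the standard one, see \cite{DK23}. For weights $0\le w_i\le1/n$, let
\[
\mu_w=\frac{\sum_iw_iy_i}{\sum_iw_i}\,,\quad
\Sigma_w=\sum_iw_i(y_i-\mu_w)(y_i-\mu_w)^\top\,,\quad
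M_w(v)=\Big(\sum_iw_i\ip{y_i-\mu_w,v}^q\Big)^{1/q}.
\]
Let $\nu_w(v)=\norm v$ for Theorem~\ref{thm:mean}, and $\nu_w(v)=(v^\top\Sigma_wv)^{1/2}$ for Theorem~\ref{thm:cov}.

\begin{algorithm}[Filtering]\label{alg:filter}\mbox{}\\
\textbf{Input:} $y_1,\dots,y_n$ and $\sigma$.\quad\textbf{Output:} $\hat\mu$ and $\hat\Sigma$.\\
Start with $w_i=1/n$ and repeat the following steps.
\begin{enumerate}
\item Use Theorem~\ref{thm:norm} to find $v$ that maximizes $M_w(v)/\nu_w(v)$ up to a factor $2$. For Theorem~\ref{thm:cov}, first multiply the centered points by $\Sigma_w^{-1/2}$.
\item If $M_w(v)\le20\sigma\,\nu_w(v)$, output $\mu_w$ and $\Sigma_w$.
\item Otherwise let $\tau_i=\ip{y_i-\mu_w,v}^q$ and multiply each $w_i$ by $1-\tau_i/\max_{i':w_{i'}>0}\tau_{i'}$.
\end{enumerate}
\end{algorithm}

In the analysis we assume $\mu^*=0$. For Theorem~\ref{thm:cov} we also assume $\Sigma^*=\Id$, since the guarantee of Step 1 and the other two steps are affine-invariant. Thus $\mathcal D$ has $\sigma$-bounded $q$-th moments in both cases.

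We condition on the event of Lemma~\ref{lem:sample}. It provides points $\bar x_i$ with good empirical moments such that $G=\{i:y_i=\bar x_i\}$ has a complement $B$ of size at most $3\e n$. We maintain the invariant
\begin{equation}\label{eq:inv}
\sum_{i\in G}(1/n-w_i)\le\sum_{i\in B}(1/n-w_i)\,.
\end{equation}

\begin{lemma}[Identifiability]\label{lem:ident}
If \eqref{eq:inv} holds, then for every unit vector $v$:
\begin{enumerate}
\item $|\ip{\mu_w,v}|\le O(\e^{1-1/q})(\sigma+M_w(v))$,
\item $|v^\top(\Sigma_w-\Sigma^*)v|\le O(\e^{1-2/q})(\sigma+M_w(v))^2$,
\item $v^\top\Sigma_wv\ge v^\top\Sigma^*v-O(\sigma^2\e^{1-2/q})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:mean} and~\ref{thm:cov}]
Every execution of Step 3 sets a new weight to zero, so there are at most $n$ iterations. We repeat Step 1 $O(\log(n/\beta))$ times and keep the best vector, so that it always succeeds except with probability $\beta/2$.

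Suppose that \eqref{eq:inv} holds. Then $\nu_w(v)\ge\norm v/2$ for all $v$, where we use part 3 of Lemma~\ref{lem:ident} for Theorem~\ref{thm:cov}. If Step 3 is executed, scale $v$ to unit length, so that $M_w(v)>10\sigma$. By Minkowski's inequality, Lemma~\ref{lem:sample} and part 1,
\[
\Big(\sum_{i\in G}w_i\tau_i\Big)^{1/q}\le2\sigma+|\ip{\mu_w,v}|\le M_w(v)/2\,.
\]
So $G$ accounts for less than half of $\sum_iw_i\tau_i=M_w(v)^q$. It therefore loses less weight than $B$, and \eqref{eq:inv} is preserved.

At termination, $M_w(v)\le40\sigma\,\nu_w(v)$ for all $v$. Part 1 now gives Theorem~\ref{thm:mean}. For Theorem~\ref{thm:cov}, part 2 gives $\nu_w(v)^2\le1+O(\sigma^2\e^{1-2/q})(1+\nu_w(v)^2)$ for unit $v$, and hence $\nu_w(v)\le2$. Thus $M_w(v)\le80\sigma$, and parts 1 and 2 give the claimed bounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ident}]
Let $s_j=\sum_{i\in G}w_i\ip{\bar x_i,v}^j$ and $a=\ip{\mu_w,v}$. By \eqref{eq:inv}, the weights $w_i\mathbf 1_{i\in G}$ arise from the uniform weights by removing total mass at most $6\e$. So $s_0\ge1-6\e$. H\"older's inequality and Lemma~\ref{lem:sample} give
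\[
|s_1|\le O(\sigma\e^{1-1/q})\,,\qquad|s_2-v^\top\Sigma^*v|\le O(\sigma^2\e^{1-2/q})\,.
\]
Again by H\"older's inequality, $b_j=\sum_{i\in B}w_i\ip{y_i-\mu_w,v}^j$ satisfies $|b_j|\le(3\e)^{1-j/q}M_w(v)^j$ for $j=1,2$. Part 1 follows from $s_1-as_0+b_1=0$. Part 2 follows from $v^\top\Sigma_wv=s_2-2as_1+a^2s_0+b_2$. The last expression is at least $s_2-s_1^2/s_0$, which gives part 3.
\end{proof}

\section{Rounding Algorithm for Admissible Polynomials}\label{sec:round}

In this section we prove Theorem~\ref{thm:norm}, assuming a comparison inequality that is established in Section~\ref{sec:compare}. We work under the following abstract condition.

\begin{definition}
Let $1\le D\le d$. A polynomial $f$ on $\R^d$ of degree at most $q$ is \emph{$D$-admissible} if for all $w\in\R^d$ and $2\le j\le q$,
\[
|f(w)|,\ \norm{\nabla f(w)}\le(1+\norm w)^q\,,\qquad\pnorm{\nabla^jf(w)}\le D^{(j-2)/4}(1+\norm w)^q\,.
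\]
\end{definition}

\begin{theorem}\label{thm:adm}
Given $D$, a $D$-admissible polynomial $f$ and $\delta\in(0,1)$, one can find in time $\exp(\sqrt D\,(L/\delta)^C)$, with probability at least $1/2$, a unit vector $w$ with $f(w)\ge\max_{\norm z=1}f(z)-C\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $A\ne0$ have rows $a_1,\dots,a_n$, and let $D=\min\{d,n^{2/q}\}$. The largest $\ell_q$-norm of a column determines $K=\norm A_{2\to q}$ up to a factor $\sqrt d$. By trying $O(L)$ scalings, we may assume $1/2\le K\le1$. We claim that $f(w)=\norm{Aw}_q^q/q!$ is $D$-admissible. Theorem~\ref{thm:adm}, applied with a small multiple of $\delta$, then finishes the proof.

The bounds on $f$ and $\nabla f$ follow from H\"older's inequality. Let $\Pi$ be a projector of rank $r$. Expanding $\norm{\Pi a_i}^2$ in an orthonormal basis of its range and using the triangle inequality in $\ell_{q/2}$, we get $(\sum_i\norm{\Pi a_i}^q)^{2/q}\le r$. Since also $\norm{a_i}\le K\le1$, we have $(\sum_i\norm{a_i}^q)^{2/q}\le D$.

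Now $\nabla^jf(w)=T/(q-j)!$ for the symmetric tensor $T=\sum_i\ip{a_i,w}^{q-j}a_i^{\otimes j}$. Applying H\"older's inequality first in $i'$ and then in $i$,
\begin{align*}
\fnorm{\Pi^{(1)}\Pi^{(2)}T}^2
&=\sum_i\ip{a_i,w}^{q-j}\sum_{i'}\ip{a_{i'},w}^{q-j}\ip{a_{i'},\Pi a_i}^2\ip{a_{i'},a_i}^{j-2}\\
&\le\norm w^{q-j}\sum_i|\ip{a_i,w}|^{q-j}\norm{\Pi a_i}^2\norm{a_i}^{j-2}
\ \le\ \norm w^{2(q-j)}\,r\,D^{(j-2)/2}\,.\qedhere
\end{align*}
\end{proof}

\paragraph{Noisy observations.}
Let $C_1$ be a sufficiently large constant depending on $q$, and set
\[
t=\lceil\sqrt D\,(L/\delta)^{C_1}\rceil\,,\qquad\ell=4t\,,\qquad J=\lceil2L/\delta^4\rceil\,,\qquad k=2\ell J+q\,.
\]
We call a quantity \emph{negligible} if its absolute value, or Frobenius norm, is at most $(dt)^Ce^{-t}$ with $C$ independent of $C_1$. By the choice of $C_1$, every negligible quantity below is at most $\delta/10$.

Let $\mathrm{He}_i$ be the monic Hermite polynomials, and define
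\[
P(s)=c\sum_{i=0}^{\ell}\frac{(\sqrt t/2)^i}{i!}\mathrm{He}_i(s)\,,
\]
where $c>0$ is chosen so that $\E_{s\sim N(0,1)}P(s)^2=1$. Let $P_*$ be the term with $i=\ell$, including the factor $c$. The next lemma, proved in Appendix~\ref{sec:conc}, says that $P(\ip{u,z})^2$ behaves like the density of $N(\sqrt t\,z,\Id)$ with respect to $N(0,\Id)$. From now on, $\E_u$ and $\E_g$ refer to standard Gaussian vectors.

\begin{lemma}\label{lem:kernel}
We have $P'=\frac{\sqrt t}2(P-P_*)$ and $\E_{s\sim N(0,1)}P_*(s)^2\le e^{-6t}$. If $z$ is a unit vector and $|\phi(u)|\le(dt+\norm u)^C$, then $\E_u[P(\ip{u,z})^2\phi(u)]-\E_g\phi(\sqrt t\,z+g)$ is negligible.
\end{lemma}

For a pseudo-expectation $\pE$ of degree at least $2\ell+2$, let
\[
Z(u)=\pE\,P(\ip{u,v})^2\,,\qquad\pE^{u}p=\pE[P(\ip{u,v})^2p]/Z(u)\,.
\]
Since $\E_uP(\ip{u,v})^2=1$ on the sphere, $Z$ is a probability density with respect to $N(0,\Id)$. We write $u\sim Z$ for a sample from it and call $u$ an \emph{observation}. The polynomial $Z$ is positive almost everywhere. So $\pE^u$ is almost surely a pseudo-expectation, of degree lower by $2\ell$, and $\E_{u\sim Z}\pE^up=\pE p$.

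We iterate this for $\pE$ of degree $k$. For a history $h=(u_1,\dots,u_r)$, let $W_h(v)=\prod_{i\le r}P(\ip{u_i,v})^2$ and $\pE^hp=\pE[W_hp]/\pE W_h$. The \emph{observation law} draws $r$ uniformly from $\{0,\dots,J-1\}$ and then makes $r$ successive observations. The \emph{Gaussian law} draws $r$ in the same way and makes the $u_i$ independent standard Gaussians. The first law has density $\pE W_h$ with respect to the second.

We will use the following two lemmas. The first is proved in Section~\ref{sec:compare} and the second at the end of this section.

\begin{lemma}[Comparison inequality]\label{lem:compare}
To every pseudo-expectation $\pE$ of degree at least $2\ell+q$ one can associate a polynomial $c_{\pE}$ of degree at most $2\ell+q$ that is non-negative on the unit sphere and satisfies
\[
\pE\,c_{\pE}\le\E_{\gamma(\pE)}f-\pE f+2\delta+C\,\E_{u\sim Z}\norm{\rho(\pE^u)-\rho(\pE)}_1\,.
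\]
Each coefficient of $c_{\pE}$ has the form $\E_u\phi(u)$, where $|\phi(u)|\le(dk+\norm u)^{Ck}$ and $\phi(u)$ can be computed from $\pE$, $f$ and $u$ in time $(dk)^{Ck}$.
\end{lemma}

\begin{lemma}\label{lem:stable}
Let $h$ follow the observation law, let $u$ be the next observation, and let $\Sigma_h$ be the covariance of $\pE^h$. Then $\E\norm{\rho(\pE^{h,u})-\rho(\pE^h)}_1^2\le\delta^4$ and $\E\norm{\Sigma_h}\le4\delta^2$.
\end{lemma}

For $\pE$ of degree $k$, define the \emph{cut polynomial}
\[
\bar c(v)=\E_{h\sim\text{Gaussian law}}\big[W_h(v)\,c_{\pE^h}(v)\big]\,.
\]
It has degree at most $k$ and is non-negative on the sphere. Let $N=(dk)^{C_2k}$, where $C_2$ depends only on $q$. For $C_2$ large enough, $N-1$ is an upper bound on all of the following:
\begin{itemize}
\item the number of monomials of degree at most $k$;
\item the second moment of $\pE W_h$ under the Gaussian law;
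\item the sum of the absolute values of the coefficients of $\bar c$;
\item the second moments of the one-sample estimators of these coefficients given by Lemma~\ref{lem:compare}.
\end{itemize}
Indeed, each of these random quantities is bounded by $(dk+\norm h+\norm u)^{Ck}$. Note that $\log N\le\sqrt D\,(L/\delta)^C$.

\begin{algorithm}[Round or Cut]\label{alg:round}\mbox{}\\
\textbf{Input:} $f$, $D$ and $\delta$.\quad\textbf{Output:} a unit vector.\\
For every multiple $\theta$ of $\delta$ with $|\theta|\le2^q+1$, let $\mathcal K$ be the set of degree-$k$ pseudo-expectations with $\pE f\ge\theta$. Repeat the following steps $\lceil4N^3/\delta^2\rceil+1$ times, or until $\mathcal K$ is empty.
\begin{enumerate}
\item Find the $\pE\in\mathcal K$ whose moment vector has the smallest Euclidean norm.
\item (Round.) Independently $N^2$ times, draw $h$ from the Gaussian law, draw $w\sim\gamma(\pE^h)$, and record $w/\norm w$.
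\item (Cut.) By sampling, compute a polynomial $\hat c$ whose coefficients are within total absolute error $\delta/4$ of those of $\bar c$. Add to $\mathcal K$ the constraint that $\hat c+\delta/4$ has non-negative pseudo-expectation.
\end{enumerate}
Output the recorded vector with the largest value of $f$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:adm}]
By Chebyshev's inequality, $N^{O(1)}$ samples suffice for all executions of Step 3 to succeed with total probability at least $0.9$. So the running time is $N^{O(1)}$. Let $z$ maximize $f$ on the sphere, and consider the $\theta$ with $f(z)-\delta<\theta\le f(z)$. As long as Step 3 succeeds, every added polynomial is non-negative on the sphere. Hence $\mathcal K$ always contains the evaluation at $z$, whose moment vector has squared norm at most $N$.

We first show that $\pE\bar c\ge-\delta$ in some iteration. Suppose that $\pE\bar c<-\delta$, and let $x,x'$ be the moment vectors in this iteration and the next. The new constraint has a coefficient vector of norm at most $N$, and $x$ violates it by at least $\delta/2$. So $\norm{x'-x}\ge\delta/(2N)$. Since $x$ is the point of smallest norm in a convex set containing $x'$,
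\[
\norm{x'}^2\ge\norm x^2+\norm{x'-x}^2\ge\norm x^2+\delta^2/(4N^2)\,.
\]
This can happen at most $4N^3/\delta^2$ times.

Now consider the first iteration with $\pE\bar c\ge-\delta$. Let $h$ follow the observation law, and let $w\sim\gamma(\pE^h)$. Then $\pE\bar c=\E_h\pE^hc_{\pE^h}$ and $\E_h\pE^hf=\pE f\ge\theta$. By Lemmas~\ref{lem:compare} and~\ref{lem:stable},
\[
\E f(w)\ge\theta-C\delta\,.
\]
Given $h$, the vector $w$ is almost surely nonzero and $\E\norm w^2=1$. If $m_h$ is its mean, then
\[
\E(\norm w-1)^2\le\operatorname{Var}\norm w^2=2\Tr\Sigma_h^2+4m_h^\top\Sigma_hm_h\le4\norm{\Sigma_h}\,.
\]
Admissibility gives $|f(w)-f(w/\norm w)|\le|\norm w-1|\,(2+\norm w)^q$. By Cauchy--Schwarz and Lemma~\ref{lem:stable}, the expectation of this bound is at most $C\delta$. Hence $\E f(w/\norm w)\ge\theta-C\delta$.

Since $|f|\le2^q$ on the sphere, the event $f(w/\norm w)\ge\theta-(C+1)\delta$ has probability at least $\delta/2^{q+1}$. By Cauchy--Schwarz, it has probability at least $(\delta/2^{q+1})^2/N$ when $h$ follows the Gaussian law instead. So Step 2 records such a vector with probability at least $0.9$.
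\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Along a sequence of $J$ observations, the density matrices $\rho$ form a martingale, and their entropies lie in $[0,L]$. Summing Fact~\ref{fact:pinsker} over the $J$ steps and dividing by $J$ gives the first bound.

For the second bound, fix $h$. Let $e$ be a top unit eigenvector of $\Sigma_h$, and let $m_h,m_{h,u}$ be the means of $\pE^h,\pE^{h,u}$. Put $a_i=\E_{s\sim N(0,1)}s^iP(s)^2$. By Lemma~\ref{lem:kernel}, $a_1$ and $a_2$ differ negligibly from $\sqrt t$ and $t+1$. On the sphere,
\[
\E_u[P(\ip{u,v})^2\ip{u,e}]=a_1\ip{v,e}\,,\qquad\E_u[P(\ip{u,v})^2\ip{u,e}^2]=1+(a_2-1)\ip{v,e}^2\,.
\]
So the next observation satisfies $\E\ip{u,e}^2\le a_2$ and
\[
\E\big[\ip{m_{h,u}-m_h,e}\ip{u,e}\big]=a_1\pE^h\big[\ip{v-m_h,e}\ip{v,e}\big]=a_1\norm{\Sigma_h}\,.
\]
By Cauchy--Schwarz, $\norm{\Sigma_h}\le2(\E\norm{m_{h,u}-m_h}^2)^{1/2}$. Finally, $\norm{m_{h,u}-m_h}\le2\norm{\rho(\pE^{h,u})-\rho(\pE^h)}_1$, and we average over $h$.
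\end{proof}

\section{Proof of the Comparison Inequality}\label{sec:compare}

In this section we prove Lemma~\ref{lem:compare}. Fix $\pE$, with mean $m_0$ and covariance $\Sigma_0$, and let $\gamma=N(m_0,\Sigma_0)$.

\paragraph{Stein's equation.}
With $\xi\sim N(0,\Sigma_0)$, define
\[
F_s(v)=\E f\big(m_0+s(v-m_0)+\sqrt{1-s^2}\,\xi\big)\,,\qquad Q(v)=\int_0^1\frac{F_s(v)-F_0(v)}s\,ds\,.
\]
Since $F_s(v)$ is a polynomial in $(s,v)$, the function $Q$ is an explicit polynomial of degree at most $q$. Gaussian integration by parts gives $s\,\partial_sF_s=\ip{v-m_0,\nabla F_s}-\ip{\Sigma_0,\nabla^2F_s}$. Dividing by $s$ and integrating,
\begin{equation}\label{eq:stein}
f(v)-\E_\gamma f=\ip{v-m_0,\nabla Q(v)}-\ip{\Sigma_0,\nabla^2Q(v)}\,.
\end{equation}
For a unit vector $z$ and $j\ge1$, we have $\nabla^jQ(z)=\int_0^1s^{j-1}\E\nabla^jf(\cdot)\,ds$, where the argument of $\nabla^j f$ has norm at most $1+\norm\xi$. Since $f$ is admissible and $\Tr\Sigma_0\le1$, there is a constant $C_0$ depending only on $q$ with
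\begin{equation}\label{eq:Q}
\norm{\nabla Q(z)},\ \norm{\nabla^2Q(z)}\le C_0\,,\qquad\pnorm{\nabla^jQ(z)}\le C_0D^{(j-2)/4}\quad(j\ge2)\,.
\end{equation}

Let $\Psi(u)=\E_{g'}\nabla Q((u+\mathrm ig')/\sqrt t)$, where $g'\sim N(0,\Id)$. This is a real polynomial map. Taylor expansion around any unit vector $z$ gives
\begin{equation}\label{eq:psi}
\Psi(\sqrt t\,z+g)=\nabla Q(z)+\sum_{j=2}^q\frac{t^{-(j-1)/2}}{(j-1)!}\,\nabla^jQ(z)[H_{j-1}(g)]\,.
\end{equation}
In particular, $\norm{\Psi(u)}\le(dt+\norm u)^C$.

\paragraph{Regularized posterior moments.}
Let $\zeta=e^{-t}$, and abbreviate $P=P(\ip{u,v})$ and $P_*=P_*(\ip{u,v})$. Define
\[
m(u)=\frac{\pE[P^2v]}{Z(u)+\zeta}\,,\qquad\Sigma(u)=\frac{\pE[P^2vv^\top]}{Z(u)+\zeta}-m(u)m(u)^\top\,.
\]
These are the mean and covariance of the mixture of $\pE^u$, with weight $Z/(Z+\zeta)$, and the point mass at $0$. So $\Sigma(u)\succeq0$ and $\norm{m(u)}^2+\Tr\Sigma(u)\le1$. The next lemma is a statement about actual unit vectors $z$, which need not be related to $\pE$.

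\begin{lemma}\label{lem:key}
For every unit vector $z$,
\[
\Big|\E_u\,P(\ip{u,z})^2\Big(\ip{z-m(u),\Psi(u)-\nabla Q(z)}+\ip{\Sigma(u),\nabla^2Q(z)}\Big)\Big|\le\delta\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Let $e(u)=\norm{m(u)-m_0}+\norm{\Sigma(u)-\Sigma_0}_1$, and define
\[
c_{\pE}(v)=\E_\gamma f-f(v)+\delta+\E_u\,P(\ip{u,v})^2\big(\ip{v-m(u),\Psi(u)}+C_0e(u)\big)\,.
\]
The claims about its degree and coefficients are immediate from this formula. Let $z$ be a unit vector. By \eqref{eq:stein} and \eqref{eq:Q}, for every $u$,
\[
f(z)-\E_\gamma f\le\ip{z-m(u),\nabla Q(z)}-\ip{\Sigma(u),\nabla^2Q(z)}+C_0e(u)\,.
\]
We average this inequality with the density $P(\ip{u,z})^2$ and apply Lemma~\ref{lem:key}. This gives $c_{\pE}(z)\ge0$.

It remains to bound $\pE c_{\pE}$. We have $\pE[P^2(v-m(u))]=\zeta\,m(u)$, so the term containing $\Psi$ contributes $\zeta\,\E_u\ip{m(u),\Psi(u)}$. This is negligible. The term containing $e$ contributes $C_0\E_{u\sim Z}e(u)$. The first and second moments of $\pE$ and $\pE^u$ are blocks of $2\rho(\pE)$ and $2\rho(\pE^u)$. Therefore
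\[
e(u)\le O(1)\Big(\norm{\rho(\pE^u)-\rho(\pE)}_1+\frac{\zeta}{Z(u)+\zeta}\Big)\,.
\]
Since $\E_{u\sim Z}[\zeta/(Z(u)+\zeta)]\le\zeta$, the claimed bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By Lemma~\ref{lem:kernel}, we may drop the factor $P(\ip{u,z})^2$ and take $u=\sqrt t\,z+g$ instead, at the cost of a negligible error. For $2\le j\le q$, let
\[
\kappa_j=t^{-(j-1)/2}\,\E_g[m(u)\otimes H_{j-1}(g)]\,,\qquad\kappa_j'=t^{-(j-2)/2}\,\E_g[\Sigma(u)\otimes H_{j-2}(g)]\,.
\]
By \eqref{eq:psi} and \eqref{eq:ibp}, the quantity to be bounded becomes
\begin{equation}\label{eq:terms}
\ip{\nabla^2Q(z),\kappa_2'-\kappa_2}-\sum_{j=3}^q\frac{\ip{\nabla^jQ(z),\kappa_j}}{(j-1)!}\,.
\end{equation}

We first show that $\kappa_j-\kappa_j'$ is negligible. By Lemma~\ref{lem:kernel}, $\partial_{u_b}P^2=\sqrt t\,(P^2-PP_*)v_b$. Hence
\[
\partial_{u_b}m_a=\sqrt t\,(\Sigma_{ab}-\Delta_{ab})\,,\qquad\Delta_{ab}(u)=\frac{\pE[PP_*\,v_b(v_a-m_a(u))]}{Z(u)+\zeta}\,.
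\]
By Cauchy--Schwarz for $\pE$,
\[
\Delta_{ab}^2\le\frac{4Z\cdot\pE P_*^2}{(Z+\zeta)^2}\le\frac{\pE P_*^2}{\zeta}\,.
\]
So $\E_u\Delta_{ab}(u)^2\le e^{-5t}$ for standard Gaussian $u$. The square of the density of $N(\sqrt t\,z,\Id)$ with respect to $N(0,\Id)$ equals $e^t$ times the density of $N(2\sqrt t\,z,\Id)$. Cauchy--Schwarz thus gives
\[
\E_g\big[|\Delta_{ab}(\sqrt t\,z+g)|\cdot\fnorm{H_{j-2}(g)}\big]\le e^{-5t/2}\,e^{t/2}\,(dt)^C\,.
\]
The map $m$ is rational with denominator at least $\zeta$, so \eqref{eq:ibp} applies to it. It follows that $\kappa_j-\kappa_j'$ is negligible. In particular, so is the first term of \eqref{eq:terms}.

Next let $j\ge3$. The tensor $\kappa_j$ is symmetric in its last $j-1$ legs, and $\kappa_j'$ is symmetric in its first two. These permutations generate all permutations of the legs. So every permutation changes $\kappa_j$ only negligibly.

Write $\nabla^jQ(z)=\sum_{a<b}T_{ab}$ as in Theorem~\ref{thm:split} below. By \eqref{eq:Q}, each $T_{ab}$ has Frobenius norm at most $(2d)^C$. In $\ip{T_{ab},\kappa_j}$ we may therefore replace $\kappa_j$ by the permuted copy of $\kappa_j'$ that has $\Sigma(u)$ on the legs $a,b$. Since $\norm{\Sigma(u)}_1\le1$, up to a negligible error we get
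\[
|\ip{T_{ab},\kappa_j}|\le t^{-(j-2)/2}\,\E_g\norm{T_{ab}[H_{j-2}(g)]}\le L^C\big(\sqrt D/t\big)^{(j-2)/2}\,.
\]
By the choice of $t$, these terms sum to at most $\delta/2$.
\end{proof}

\section{Splitting a Tensor along Pairs of Legs}

In this section we prove the decomposition used above. It holds for arbitrary tensors.

\begin{theorem}\label{thm:split}
Every tensor $T$ of order $2\le j\le q$ can be written as $T=\sum_{a<b}T_{ab}$ such that for all $a<b$,
\[
\norm{T_{ab}}_{a|b}\le L^C\pnorm T\qquad\text{and}\qquad\E_g\norm{T_{ab}[H_{j-2}(g)]}\le L^C\pnorm T\,.
\]
In the second bound, $H_{j-2}(g)$ is contracted with the legs other than $a$ and $b$.
\end{theorem}

The proof alternates between the following two lemmas.

\begin{lemma}\label{lem:peel}
A tensor $T$ of order $j\ge3$ is a sum of at most $L^j$ tensors $S$, each of which has a leg $c$ such that $\norm S_{\{a\}}\le2j\pnorm T$ for all $a\ne c$.
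\end{lemma}

\begin{lemma}\label{lem:contract}
Let $S$ have order at least $3$, and let $\norm S_{\{a\}}\le1$ for all legs $a\ne c$. If leg $c$ is contracted with $h\sim N(0,\Id)$, then $\E\pnorm{S[h]}^2\le CL$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\pnorm T=1$. We prove the first bound by induction on $j$. For $j=2$ we have $\norm T\le\sqrt2$. For $j\ge3$, it suffices to split each tensor $S$ from Lemma~\ref{lem:peel}. Let $c$ be its exceptional leg.

For every $h\in\R^d$, the induction hypothesis gives $S[h]=\sum_{a<b}S_{ab}(h)$, where $a,b\ne c$ and $\norm{S_{ab}(h)}_{a|b}\le L^C\pnorm{S[h]}$. Among all such decompositions we take the one of smallest Euclidean norm, which is measurable in $h$. For $h\sim N(0,\Id)$, let
\[
S_{ab}=\E[h\otimes S_{ab}(h)]\,,
\]
with $h$ placed on leg $c$. Then $\sum_{a<b}S_{ab}=\E[h\otimes S[h]]=S$.

Consider a partition of the legs into two parts that separates $a$ from $b$. Let $U$ and $V$ be tensors of unit Frobenius norm on the two parts, where $U$ is on the part containing $c$. Since $\E\fnorm{U[h]}^2=1$,
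\[
\ip{S_{ab},U\otimes V}=\E\ip{S_{ab}(h),U[h]\otimes V}\le\big(\E\norm{S_{ab}(h)}_{a|b}^2\big)^{1/2}\le L^C\big(\E\pnorm{S[h]}^2\big)^{1/2}.
\]
By Lemma~\ref{lem:contract}, this is at most $L^C$ for a larger $C$. This completes the induction.

For the second bound, by \eqref{eq:decouple} and Jensen's inequality we may replace $H_{j-2}(g)$ by $g_1\otimes\dots\otimes g_{j-2}$, losing a constant factor. We contract one leg $c\notin\{a,b\}$ at a time. If $I$ separates $a$ from $b$, then so does $I\cup\{c\}$. So by Fact~\ref{fact:series}, each contraction increases the expectation of $\norm\cdot_{a|b}^2$ by a factor of at most $CL$. After $j-2$ contractions, $\norm\cdot_{a|b}$ is the operator norm.
\end{proof}

In the remaining two proofs, $G_I(S)$ denotes the Gram matrix $XX^\top$ of the flattening $X$ of $S$ with rows indexed by $I$. Thus $\norm S_I^2=\norm{G_I(S)}$. Applying a projector to legs outside $I$ can only decrease $G_I(S)$ in the semidefinite order.

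\begin{proof}[Proof of Lemma~\ref{lem:peel}]
Let $\pnorm T=1$. We define a decreasing sequence of projectors, starting from $\Pi_0=\Id$. Given $\Pi_p$, let
\[
Y_p=\sum_{a\ne b}G_{\{a\}}\big(\Pi_p^{(a)}\Pi_p^{(b)}T\big)\,.
\]
This matrix is positive semidefinite, is supported on the range of $\Pi_p$, and has trace at most $j^2\rank\Pi_p$. Let $\Pi_{p+1}$ project onto its eigenvectors with eigenvalue greater than $2j^2$. The rank at least halves in each step. So at most $L$ of the projectors $E_p=\Pi_p-\Pi_{p+1}$ are nonzero, and they sum to $\Id$. Moreover, $E_pY_pE_p\preceq2j^2\Id$.

Decompose $T$ into the blocks $S=E_{p_1}^{(1)}\cdots E_{p_j}^{(j)}T$. For a given block, let $c$ be a leg with the largest index $p_c$. Let $a\ne c$ and $p=p_a$. Since $E_{p_c}\Pi_p=E_{p_c}$, the block arises from $\Pi_p^{(a)}\Pi_p^{(c)}T$ by applying $E_p$ to leg $a$ and projectors to the other legs. Hence $G_{\{a\}}(S)\preceq E_pY_pE_p\preceq2j^2\Id$.
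\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Fix two distinct legs $a,b\ne c$. We will write $S=S'+S''$ such that
\begin{equation}\label{eq:four}
\norm{S'}_{\{a\}},\ \norm{S'}_{\{a,c\}},\ \norm{S''}_{\{b\}},\ \norm{S''}_{\{b,c\}}\ \le\ 1\,.
\end{equation}
This suffices. Indeed, for every projector $\Pi$,
\[
\fnorm{\Pi^{(a)}\Pi^{(b)}S[h]}\le\sqrt{\rank\Pi}\,\big(\norm{S'[h]}_{\{a\}}+\norm{S''[h]}_{\{b\}}\big)\,.
\]
By Fact~\ref{fact:series}, both norms on the right have second moment at most $CL$, and there are at most $q^2$ pairs $a,b$.

Let $G=G_{\{a,c\}}(S)$, and let $\Lambda$ be the projector on $\R^d\otimes\R^d$ onto the eigenvectors of $G$ with eigenvalue greater than $1$. Let $S''$ be obtained by applying $\Lambda$ to the legs $a,c$ of $S$, and let $S'=S-S''$. Write $\Tr_c$ for the partial trace over leg $c$, so that $\Tr_cG=G_{\{a\}}(S)\preceq\Id$.

The matrix $G_{\{a,c\}}(S')=(\Id-\Lambda)G$ is at most $\Id$ and at most $G$. This gives the second bound in \eqref{eq:four} and, after taking the partial trace, the first. The third holds because $\Lambda$ does not act on leg $b$.

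For the fourth, note that $\Lambda\preceq G$, so $\Tr_c\Lambda\preceq\Id$. Index the legs $a,b,c$ by $i,l,o$, and all remaining legs by $x$. Let $U\in\R^{d\times d}$ have unit Frobenius norm. The contraction of $U$ with the legs $b,c$ of $S''$ has entries
\[
\sum_{o,i',o'}\Lambda_{(i,o),(i',o')}\,V_{(o,i',o'),x}\,,\qquad\text{where}\quad V_{(o,i',o'),x}=\sum_lU_{l,o}\,S_{i',l,o',x}\,.
\]
In other words, it is the matrix $\Gamma V$, where $\Gamma_{i,(o,i',o')}=\Lambda_{(i,o),(i',o')}$. We have $\fnorm V\le\norm S_{\{b\}}\fnorm U\le1$ and $\Gamma\Gamma^\top=\Tr_c(\Lambda^2)=\Tr_c\Lambda\preceq\Id$. Therefore $\fnorm{\Gamma V}\le1$, which is the fourth bound.
\end{proof}

\begin{thebibliography}{DKK+16}\small
\bibitem[Bar90]{Bar90} A.~D. Barbour. Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields}, 1990.
\bibitem[BBH+12]{BBH+12} B. Barak, F. Brand\~ao, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. STOC 2012.
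\bibitem[BH13]{BH13} F. Brand\~ao, A. Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.
\bibitem[BKS17]{BKS17} B. Barak, P. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC 2017.
\bibitem[BRS11]{BRS11} B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS 2011.
\bibitem[CFLP00]{CFLP00} R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
\bibitem[DHPT25]{DHPT25} I. Diakonikolas, S. Hopkins, A. Pensia, S. Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. STOC 2025.
\bibitem[DK23]{DK23} I. Diakonikolas, D. Kane. \emph{Algorithmic High-Dimensional Robust Statistics}. Cambridge University Press, 2023.
\bibitem[DKK+16]{DKK+16} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
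\bibitem[DKK+17]{DKK+17} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Being robust (in high dimensions) can be practical. ICML 2017.
\bibitem[DKP20]{DKP20} I. Diakonikolas, D. Kane, A. Pensia. Outlier robust mean estimation with subgaussian rates via stability. NeurIPS 2020.
\bibitem[Eld13]{Eld13} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 2013.
\bibitem[EM22]{EM22} A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory}, 2022.
\bibitem[HL18]{HL18} S. Hopkins, J. Li. Mixture models, robustness, and sum of squares proofs. STOC 2018.
\bibitem[HL19]{HL19} S. Hopkins, J. Li. How hard is robust mean estimation? COLT 2019.
\bibitem[HT26]{HT26} S. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.
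\bibitem[JWX26]{JWX26} F.~G. Jeronimo, P. Wu, H. Xu. An argmax principle for sum-of-squares relaxations on the sphere. arXiv:2608.02594.
\bibitem[KSS18]{KSS18} P. Kothari, J. Steinhardt, D. Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.
\bibitem[LKH23]{LKH23} T.-C. Lin, I. Kim, M.-H. Hsieh. A new operator extension of strong subadditivity of quantum entropy. \emph{Lett. Math. Phys.}, 2023.
\bibitem[LRV16]{LRV16} K. Lai, A. Rao, S. Vempala. Agnostic estimation of mean and covariance. FOCS 2016.
\bibitem[NST23]{NST23} G. Novikov, D. Steurer, S. Tiegel. Robust mean estimation without moments for symmetric distributions. NeurIPS 2023. arXiv:2302.10844.
\bibitem[Que98]{Que98} M. Queyranne. Minimizing symmetric submodular functions. \emph{Math. Programming}, 1998.
\bibitem[SCV18]{SCV18} J. Steinhardt, M. Charikar, G. Valiant. Resilience: a criterion for learning in the presence of arbitrary outliers. ITCS 2018.
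\bibitem[Sto26]{Sto26} A. Storozhenko. On the SoS certifiability of log-concave distributions. arXiv:2609.30105.
\bibitem[Tro15]{Tro15} J. Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.}, 2015.
\bibitem[Wat18]{Wat18} J. Watrous. \emph{The Theory of Quantum Information}. Cambridge University Press, 2018.
\end{thebibliography}

\appendix
\section{Concentration Bounds}\label{sec:conc}

\begin{fact}[{\cite[Theorem 4.1.1]{Tro15}}]\label{fact:series}
Let $A_i\in\R^{d_1\times d_2}$, let the $h_i$ be independent standard Gaussians, and let $V=\max\{\norm{\sum_iA_iA_i^\top},\norm{\sum_iA_i^\top A_i}\}$. Then $\Pr(\norm{\sum_ih_iA_i}\ge s)\le(d_1+d_2)e^{-s^2/(2V)}$. In particular, if leg $c\notin I$ of a tensor $S$ is contracted with $h\sim N(0,\Id)$, then
\[
\E\norm{S[h]}_I^2\le CL\cdot\max\{\norm S_I^2,\norm S_{I\cup\{c\}}^2\}\,.
\]
\end{fact}

The next fact is the quantum Pinsker inequality (see \cite{Wat18}), averaged over $\rho$.

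\begin{fact}\label{fact:pinsker}
Let $\mathcal S(\rho)=-\Tr\rho\ln\rho$. If $\rho$ is a random density matrix with mean $\bar\rho$, then $\E\norm{\rho-\bar\rho}_1^2\le2(\mathcal S(\bar\rho)-\E\,\mathcal S(\rho))$.
\end{fact}

\begin{lemma}\label{lem:sample}
Let $x_1,\dots,x_n$ be independent samples from a distribution with mean $0$, covariance $\Sigma^*$ and $\sigma$-bounded $q$-th moments. Let $n\ge Cd^q\log(2/\beta)/\e^2$ for a large absolute constant $C$. With probability at least $1-\beta/2$, there are $\bar x_1,\dots,\bar x_n$ with $\bar x_i=x_i$ for all but $2\e n$ indices such that for all unit vectors $v$,
\[
\Big|\frac1n\sum_i\ip{\bar x_i,v}\Big|\le2\sigma\e^{1-1/q}\,,\quad
\Big|\frac1n\sum_i\ip{\bar x_i,v}^2-v^\top\Sigma^*v\Big|\le2\sigma^2\e^{1-2/q}\,,\quad
\frac1n\sum_i\ip{\bar x_i,v}^q\le2\sigma^q\,.
\]
\end{lemma}

\begin{proof}
Let $R=\sigma\sqrt d\,\e^{-1/q}$. Let $\bar x_i=x_i$ if $\norm{x_i}\le R$, and $\bar x_i=0$ otherwise. Since $\E\norm{x_i}^q\le\sigma^qd^{q/2}$, each point is changed with probability at most $\e$. A Chernoff bound controls the number of changed points.

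By H\"older's inequality, the truncation changes $\E\ip{x_i,v}^j$ by at most $\sigma^j\e^{1-j/q}$ for $j=1,2$. It does not increase the $q$-th moment. For $j\in\{1,2,q\}$, the bounded differences inequality gives
\[
\Big\lVert\frac1n\sum_i\bar x_i^{\otimes j}-\E\bar x_1^{\otimes j}\Big\rVert_{\mathrm F}\le O\Big(R^j\sqrt{\log(2/\beta)/n}\Big)\le\sigma^j\e^{1-j/q}
\]
with probability at least $1-\beta/8$. The three bounds follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The formula for $P'$ follows from $\mathrm{He}_i'=i\,\mathrm{He}_{i-1}$. Let
\[
F(s)=e^{\sqrt t\,s/2-t/4}=e^{-t/8}\sum_{i\ge0}\frac{(\sqrt t/2)^i}{i!}\mathrm{He}_i(s)\,.
\]
Then $F(\ip{u,z})^2$ is the density of $N(\sqrt t\,z,\Id)$ with respect to $N(0,\Id)$. The terms of the series are orthogonal in $L^2(N(0,1))$, and their squared norms are the probabilities of the Poisson distribution with mean $t/4$. The terms with $i\ge4t$ have total squared norm at most $(e/16)^{4t}\le e^{-7t}$. Since $P$ is the normalized truncation of $F$, both $\E P_*^2$ and $\E(P-F)^2$ are at most $2e^{-7t}\le e^{-6t}$.

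By Cauchy--Schwarz, with $P$ and $F$ evaluated at $\ip{u,z}$,
\[
|\E_u(P^2-F^2)\phi|\le e^{-3t}\Big((\E_uP^2\phi^2)^{1/2}+(\E_uF^2\phi^2)^{1/2}\Big)\,.
\]
Both expectations on the right are at most $(dt)^C$. This is clear for $F$. For $P$, the component of $u$ orthogonal to $z$ remains standard Gaussian. For the component along $z$, the Hermite recurrence shows that multiplication by $s$ increases the $L^2$-norm of a polynomial of degree $i$ by a factor of at most $2\sqrt{i+1}$.
\end{proof}

\end{document}
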